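\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Car}{\mathscr{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
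\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\tp}{top}

\begin{document}

\title[Absolutely Simple Jacobians over Finite Fields]{Absolutely Simple Jacobians of Every Large Genus over Finite Fields of Odd Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a finite field of odd characteristic $p$. Howe and Zhu asked whether there are absolutely simple Jacobians of every dimension over $k$. We prove that there are in all but finitely many dimensions: for every sufficiently large $g$, some curve of genus $g$ over $\F_p$ has an ordinary and absolutely simple Jacobian. The curves are degree $p$ covers of the line, and the proof studies the $p$-adic variation of their Frobenius eigenvalues in linear families.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over a field $k$. Its Jacobian is \emph{absolutely simple} if it has no proper nonzero abelian subvariety over $\bar k$. Howe and Zhu show in \cite{HZ} that every field carries absolutely simple abelian varieties of every dimension, and in \S1 of that paper they ask whether the same is true of Jacobians. They single out finite fields as the open case and settle it for $g=2$ and $g=3$. The difficulty is that a fixed finite field has only finitely many curves of each genus, so one cannot specialize from the generic curve. We answer their question over every finite field of odd characteristic, in all but finitely many genera.

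\subsection{Absolutely simple Jacobians in every large genus}

\begin{theorem}\label{thm.main}
For every odd prime $p$ there is an integer $g_0(p)$ with the following property. For every $g\geq g_0(p)$ there is a smooth, projective, geometrically connected curve $C$ of genus $g$ over $\F_p$ whose Jacobian is ordinary and absolutely simple.
\end{theorem}

\begin{rem}
By base change, the theorem holds over every field of characteristic $p$, with the same $g_0(p)$. Our curves have equations $u(t)w^p-w=\phi(t)$ with $u,\phi\in\F_p(t)$. The characteristic polynomial of every power of Frobenius on $C$ is irreducible over $\Q$.
\end{rem}

\begin{rem}
The theorem leaves the question open for the finitely many genera $4\le g<g_0(p)$, and we do not treat $p=2$. See \S\ref{subsec.further}.
\end{rem}

\subsection{Previous works}

The question has a positive answer in characteristic zero by Mori \cite{Mori} and Zarhin \cite{Zarhin}, and over $\Fb$ by Chai and Oort \cite{CO}. Over fields transcendental over $\F_p$ it follows from the monodromy results of Katz and Sarnak \cite{KS}.

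Over finite fields, the closest results come from sieving. Chavdarov \cite{Chav} proved that in a family of curves of fixed genus with large monodromy, almost all members over $\F_{q^n}$ have absolutely simple Jacobian as $n\to\infty$. Kowalski \cite{Kow} made this quantitative and allowed $g$ to grow, provided that it stays much smaller than $q$. Theorem \ref{thm.main} lies in the opposite range, where $q$ is fixed and $g\to\infty$.

In that range, Aubry and Blache \cite{AB} conditionally obtained infinitely many hyperelliptic curves with irreducible $L$-polynomial. Elkies, Howe and Ritzenthaler \cite{EHR} gave a lower bound, growing very slowly with $g$, for the dimension of the largest simple factor of any Jacobian. Koymans, Pagano and Shusterman \cite{KPS} used the method of Smith \cite{Smith} to prove nonvanishing for almost all quadratic $L$-functions over a fixed field. Such a result excludes a prescribed factor, whereas we must exclude all factors at once.

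\subsection{Proof strategies}

We fix a cyclic cover $X\to\PP^1$ of degree $p-1$ and consider Artin--Schreier covers $z^p-z=f$ of $X$, where $f$ is an eigenfunction for the deck group with simple poles. Our curves $C_f$ are the quotients of these covers by $\F_p^\times$. Passing to the quotient removes the extra endomorphisms and the congruence condition on the genus. As in the Deuring--Shafarevich formula, the Weil polynomial of $C_f$ is known modulo $p$.

We place most of the poles at places whose degree $D$ is a power of $p$, with $D\asymp g^{3/4}$. An analogue of the R\'edei matrix then produces a $\Q_p$-irreducible factor containing all but $O(D)$ of the unit roots. Any other factor over $\Q$ has degree $O(D)$, so the first few power sums of its roots are integers of size $O(D)$. We choose $f$ so that, for every candidate factor, these power sums are not all congruent to such integers modulo a power of $p$ of size about $D^{1.05}$. Factors of bounded degree need a separate argument.

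The main task is thus to prescribe Frobenius eigenvalues to a $p$-adic precision that grows with $g$. A polynomial method reduces this to showing that certain multilinear forms of \emph{fixed} order have large rank. We compute these forms with the Cartier operator and bound their rank by choosing the poles at random.

Several ideas come from elsewhere. The use of iterated differences over cubes of twists follows Smith \cite{Smith}. Lemma \ref{lemma.binom} is in the spirit of Wilson \cite{Wilson}. In Proposition \ref{prop.solve}, the passage from rank to singular loci is an argument of the kind found in \cite{CM,KLP}, and the device of differentiating a minimal vanishing product comes from the theory of $F$-pure thresholds, as in \cite{BS}.

\subsection{Organization of the paper.} In \S2 we construct the curves and a matrix that interpolates their unit roots. In \S3 we prove a criterion for solving systems of $p$-adic congruences, and in \S4 we prove the rank estimate that it requires. In \S5 we exclude each type of factor and prove Theorem \ref{thm.main}.

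\subsection{AI use statement} This paper was written by a large language model.

\section{Preliminaries}

Throughout, $p$ is an odd prime. Let $v$ be the valuation on $\overline{\Q}_p$ with $v(p)=1$, and let $\m$ be the maximal ideal of its valuation ring. Fix a nontrivial character $\psi$ of $\F_p$, and put $\pi=\psi(1)-1$ and $\cO=\Z_p[\pi]$. Then $\pi^{p-1}/p\equiv-1 \bmod \m$, and $p\in\pi^2\cO$. We write $\cO'$ for the ring of integers of a finite extension of $\Q_p(\pi)$.

\subsection{Differences and ranks}

Let $W$ be a finite $\F_p$-vector space, or a coset of one, and put $\Delta_hF(f)=F(f+h)-F(f)$. A function $G:W\to\F_p$ has \emph{degree} at most $d$ if its $(d+1)$-fold differences vanish. This is the degree of the reduced polynomial representing $G$. The minimum distance of Reed--Muller codes gives
\begin{equation}\label{eq.RM}
\#\{f: G(f)\neq0\}\geq p^{-\deg G}\,\#W\qquad\text{if }G\neq0 .
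\end{equation}

\begin{lemma}\label{lemma.binom}
Let $F:W\to\Z_p$ and $\kappa>0$. Suppose that for all $l\ge1$, every nonzero value $\delta$ of an $l$-fold difference of $F$ satisfies $l\leq\kappa p^{v(\delta)}$. Then $\binom Fn \bmod p$ has degree at most $\kappa n$.
\end{lemma}

\begin{proof}
For $e\in\{0,1\}^d$ we have $F(f+\sum e_jh_j)=\sum_Je^J\delta_J$, where $J$ runs over the subsets of $\{1,\dots,d\}$ and $\delta_J$ is a $\#J$-fold difference. Hence in $\F_p[[T]]$
\[(1+T)^{F(f+\sum e_jh_j)}=(1+T)^{F(f)}\prod_{J\neq\emptyset}\Bigl(1+e^J\bigl((1+T)^{\delta_J}-1\bigr)\Bigr).\]
The $d$-fold difference is the sum of the terms in which the sets $J$ cover $\{1,\dots,d\}$. Since $(1+T)^{\delta_J}-1$ has order $p^{v(\delta_J)}\geq\#J/\kappa$, this sum has order at least $d/\kappa$. Now take the coefficient of $T^n$.
\end{proof}

By Lucas's theorem, $\binom{F-c-1}{p^K-1} \bmod p$ is the indicator function of the congruence $F\equiv c \bmod p^K$. Taking coordinates, we obtain the following.

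\begin{corollary}\label{cor.indicator}
Suppose that the $l$-fold differences of $F:W\to\cO'$ have valuation at least $c_1l-c_2$, with $c_1>0$. Then the indicator function of any level set of $F \bmod p^K$ has degree bounded in terms of $c_1,c_2,K,\cO'$.
\end{corollary}

An element $\mu=\sum a_\gamma[\gamma]$ of the group ring $\cO'[W^\vee]$ defines a function $\mu(f)=\sum a_\gamma\psi(\gamma(f))$. Its $k$-fold differences are divisible by $\pi^k$, and
\begin{equation}\label{eq.diff}
\pi^{-k}\Delta_{h_1}\cdots\Delta_{h_k}\mu\equiv\sum_\gamma a_\gamma\,\gamma(h_1)\cdots\gamma(h_k) \mod \m .
\end{equation}
We denote this residue class by $\mu[h_1,\dots,h_k]$. Let $\eps_1,\dots,\eps_k$ be commuting variables of square zero, and let $\tp$ denote the coefficient of $\eps_1\cdots\eps_k$. Then $\mu[h_1,\dots,h_k]$ is obtained by substituting $[\gamma]\mapsto\prod(1+\gamma(h_j)\eps_j)$ and applying $\tp$.

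Now let $\T:W_1\times\dots\times W_k\to\F_p$ be multilinear, with $k\geq2$. Its \emph{bias} is the probability that $\T(\,\cdot\,,h_2,\dots,h_k)=0$ for uniformly random $h_2,\dots,h_k$. Its \emph{rank} $\rk\T$ is its partition rank over $\Fb$. This is the least number of terms needed to write $\T$ over $\Fb$ as a sum of products of two multilinear forms in complementary nonempty sets of the arguments. Rank is subadditive and Galois invariant. On restriction to subspaces it drops by at most the sum of their codimensions.

\begin{theorem}[Chen--Ye]\label{thm.CY}
There is $c(k,p)>0$ such that $\rk\T\geq c(k,p)\log_p(1/\bias\T)$.
\end{theorem}

Indeed, by \cite[Proposition 4.4]{CY} the analytic rank $\log_p(1/\bias\T)$ is at most a constant times the geometric rank, and the geometric rank is at most $\rk\T$ by \cite{KMZ}.

We also use the following standard consequence of $k$ applications of Cauchy--Schwarz \cite{BNS}. Suppose that $\mathcal Z\subseteq\prod W_j$ is defined by conditions each of which omits one of the $k$ arguments. If $\T$ vanishes on $\mathcal Z$, then
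\begin{equation}\label{eq.box}
\#\mathcal Z\leq(\bias\T)^{2^{-k}}\prod_j\#W_j .
\end{equation}

\subsection{The curves}

Let $n_0>p$ be a prime with $n_0\equiv1 \bmod (p-1)$. It will be fixed in terms of $p$ in Proposition \ref{prop.extra}. Let $\gamma_0$ generate $H=\F_p^\times$, and let $X/\F_p$ be the smooth projective curve
\[y^{p-1}=\gamma_0\bigl(1-1/A(t)\bigr),\qquad A(t)=t^{p^{n_0}}-t .\]
The group $H$ acts by $\theta^*y=\theta y$. The map $t:X\to\PP^1$ is totally ramified over the zeros of $A(A-1)$ and unramified elsewhere, so $g_X=(p^{n_0}-1)(p-2)$. The function $y$ has simple poles over the zeros of $A$. There is a single place $\infty$ over $t=\infty$.

Let $\Car$ be the Cartier operator. It is $\F_p$-linear, and we always extend it \emph{linearly} to larger coefficient rings. For a place $w$ and a function $f$ regular at $w$, let $\Tr_wf\in\F_p$ be the trace of $f(w)$.

\begin{lemma}\label{lemma.X}
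The eigenvalues of $\Car$ on $H^0(X,\Omega)$ lie in $\mu_{n_0(p-1)}\setminus\{1\}$.
\end{lemma}

\begin{proof}
The curve $X\setminus\infty$ is the \'etale cover $A(t)=\gamma_0/(\gamma_0-y^{p-1})$ of $X_0=\PP^1_y\setminus\{y^{p-1}=\gamma_0\}$. Count its points with additive characters. The numerator of the zeta function of $X$ is then a product, over the Frobenius orbits of elements $c\in\F_{p^{n_0}}^\times$, of Artin--Schreier $L$-functions on $X_0\otimes\F_p(c)$. If $c$ has degree $n\in\{1,n_0\}$, its factor is congruent modulo $\pi$ to the zeta function of $X_0\otimes\F_{p^n}$, hence to $(1-T^{n(p-1)})/(1-T^n)$. The product has degree $g_X$ and does not vanish at $T=1$. By Manin's congruence it equals $\det(1-T\Car)$.
\end{proof}

For an $H$-stable set $S$ of places, viewed as a reduced divisor, put
\[\W_S=\{f\in H^0(X,\cO_X(S)):\theta^*f=\theta f\text{ for all }\theta\in H\}.\]
For $S$ nonempty and $f\in\W_S$, put $L(f,T)=\prod_{w\notin S}(1-\psi(\Tr_wf)T^{\deg w})^{-1}$. This is unchanged when $f$ is multiplied by $\theta\in H$, so it has coefficients in $\Z$. We call its reciprocal zeros of valuation $0$ the \emph{unit roots of $f$}. Modulo $\pi$, $L(f,T)$ is the zeta function of $X\setminus S$. So there are $g_X-1+\deg S$ unit roots, and their reductions are the eigenvalues in Lemma \ref{lemma.X} together with the roots of
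\begin{equation}\label{eq.DS}
(T-1)^{-1}\prod_{w\in S}(T^{\deg w}-1).
\end{equation}
By the residue sequence, these are also the eigenvalues of $\Car$ on $H^0(X,\Omega(S))$.

Let $C_f$ be the quotient of the cover $z^p-z=f$ of $X$ by the action $(y,z)\mapsto(\theta y,\theta z)$ of $H$.

\begin{lemma}\label{lemma.curve}
If $f$ has a pole at every place of $S$, then $C_f$ is a geometrically connected ordinary curve of genus $g_X-1+\deg S$, and $L(f,T)$ is the numerator of its zeta function.
\end{lemma}

\begin{proof}
The cover is geometrically connected and is Galois over $\PP^1$ with group $\F_p\rtimes H$. The permutation representation on the cosets of $H$ is $1\oplus\operatorname{Ind}_{\F_p}\psi$, which identifies the numerator. Its degree is $2g_X-2+2\deg S$, since every pole has conductor $2$. Half of its reciprocal roots are units.
\end{proof}

\subsection{Frobenius over a group ring}

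Let $\W\subseteq\W_S$ be a subspace with basis $(f_i)$ and dual basis $(\gamma_i)$. Put
\[E=\prod_i[\gamma_i]^{f_i},\qquad\text{where}\quad[\gamma]^f:=\sum_{l<p}\binom fl([\gamma]-1)^l\in\F_p(X)\otimes\F_p[\W^\vee].\]
Fix $\nu$ large, let $V^+=H^0(X,\Omega(\nu S))$, and fix a free $\Z_p$-module lifting $V^+$.

\begin{proposition}\label{prop.Psi}
The operator $\Car E:\eta\mapsto\Car(E\eta)$ on $V^+\otimes\F_p[\W^\vee]$ lifts to an operator $\Psi$ over $\Z_p[\W^\vee]$ such that, for every $f\in\W$, the unit eigenvalues of $\Psi(f)$ are the unit roots of $f$, with multiplicity.
\end{proposition}

\begin{proof}
The cover $z_i^p-z_i=f_i$ of $X\setminus S$ defines a rank one local system of $\Z_p[\W^\vee]$-modules. Its geometric cohomology with compact support is a perfect complex, compatible with change of coefficients \cite[Rapport, \S4]{SGA}. With coefficients in the residue field $\F_p$, this cohomology lies in degree $1$. So the complex is a free module $\mathcal H$ in degree $1$. By \cite{Crew,EK}, the $L$-function of a $p$-adic \'etale local system differs from the alternating product of the determinants of $1-T\,\mathrm{Frob}$ on its compactly supported cohomology by a unit on the closed unit disc. Hence the eigenvalues of Frobenius on $\mathcal H$ specialize to the unit roots of $f$. Sign conventions do not matter, since $L(-f,T)=L(f,T)$.

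Let $\mathrm{Fr}$ be the $p$-th power map of $\cO_X$. It multiplies $\prod[\gamma_i]^{z_i}$ by $E$. So for large $\nu$, the extension by zero of our local system modulo $p$ is the kernel of the surjective endomorphism $1-E\,\mathrm{Fr}$ of the \'etale sheaf $\cO_X(-\nu S)\otimes\F_p[\W^\vee]$. It follows that $\mathcal H/p$, with its Frobenius, becomes isomorphic over $\Fb$ to the bijective part of $E\,\mathrm{Fr}$ on $H^1(X,\cO_X(-\nu S))\otimes\F_p[\W^\vee]$. By the Noether--Deuring theorem they are isomorphic over $\F_p$. The Serre dual of $E\,\mathrm{Fr}$ is $\Car E$. Its bijective and nilpotent parts are both free. We lift the first by the dual of $\mathcal H$ and the second arbitrarily.
\end{proof}

Let $f\in\W$, and let $h_1,\dots,h_k\in\W$ involve pairwise disjoint sets of basis vectors. Consider the map to $(\cO/\pi^2)[\eps_1,\dots,\eps_k]$ given by $[\gamma]\mapsto\psi(\gamma(f))\prod(1+\gamma(h_j)\eps_j)$. It kills each $([\gamma_i]-1)^3$, and expanding factor by factor shows that
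\begin{equation}\label{eq.E}
E\longmapsto(1+\pi f)\prod_j(1+\eps_jh_j).
\end{equation}

We use Schur complements in the following form. Let $B$ be an endomorphism of a free module $V=U\oplus U'$ over a local ring, and let $U''$ be a summand such that $B:U'\to V/U''$ is bijective. For $b\in U$ there is a unique $\tilde b\in b+U'$ with $B\tilde b\in U''$. The \emph{Schur complement} is the map $\Xi:U\to U''$ with $\Xi b=B\tilde b$. Its determinant is a unit multiple of $\det B$.

\subsection{The choice of poles}\label{subsec.poles}

Let $z_0>n_0$ be a constant, to be fixed in terms of $p$ in \S\ref{subsec.final}. A quantity is called \emph{bounded} if it has a bound depending on $p$ but not on $z_0$ or $g$. Implied constants may depend on $p$ and $z_0$, and $g$ is always large in terms of both.

Write $g-g_X+1=m_0n_0+(p-1)n$ with $1\leq m_0\leq p-1$. Let $D$ be the power of $p$ with $n^{3/4}\leq D<pn^{3/4}$, and write $n=rD+\rho$ with $D\leq\rho<2D$. Thus $r\asymp D^{1/3}$.

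\begin{lemma}\label{lemma.partition}
There are pairwise coprime integers $d_1<\dots<d_s$ with sum $\rho$ such that:
\begin{enumerate}
\item $s$ is bounded independently of $n_0$, and $D^{0.05}\leq d_i\leq D/(2^{p+1}p^2)$;
\item every prime factor of every $d_i$ exceeds $z_0$;
\item the polynomials $T^{(p-1)d_i}-1$ have at most $D^{0.1}$ irreducible factors over $\F_p$ in total.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon=2^{-p-2}p^{-2}$, and start with the remainder $u=\rho$. While $u>\rho^{0.09}$, put $u'=\min(u,\epsilon\rho)$. Take the least unused prime $\ell>z_0$ and an exponent $a$ with $x=u'/\ell^a\asymp\rho^{0.06}$. By Ingham's prime number theorem in short intervals \cite{Ingham}, there is an unused prime $\ell'\in[x-2x^{2/3},x-x^{2/3}]$. Take $d=\ell^a\ell'$ as a part and subtract it from $u$. The order of $p$ modulo $\ell^c$ is $\gg\ell^c$, so $T^{(p-1)d}-1$ has $O(\ell'\log\rho)$ irreducible factors.

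Since $u'-d\asymp u'\rho^{-0.02}$, the process stops after at most $2/\epsilon+50$ steps, with $\rho^{0.07}\ll u\leq\rho^{0.09}$. By Vinogradov's asymptotic formula for sums of three primes, $u$ is a sum of three or four distinct unused primes exceeding $u^{0.9}$. These are the remaining parts, and they contribute $O(\rho^{0.09})$ factors.
\end{proof}

We take $S=S_0\cup S_1$ as follows. The set $S_0$ consists of places $Q_1,\dots,Q_{m_0}$ of degree $n_0$ over zeros of $A$, and of places $R_1,\dots,R_s$, where $R_i$ lies over an inert place of $\PP^1$ of degree $d_i$. The latter exist by the Chebotarev density theorem. All places in $S_0$ have degree prime to $p$.

Next choose $x_1,\dots,x_r\in X(\F_{p^D})$ independently and uniformly at random. With probability $1-o(1)$ they lie over distinct places of $\PP^1$ of degree $D$, and we discard the other outcomes. Let $w_i$ be the place of $x_i$, let $P_i$ be its $H$-orbit, and put $S_1=\bigcup P_i$. Each $P_i$ consists of $p-1$ places of degree $D$, so $g_X-1+\deg S=g$. We put
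\[\W=\W_{S_0}\oplus\W_{P_1}\oplus\dots\oplus\W_{P_r}.\]
Group the $P_i$ into consecutive \emph{blocks} of size $\lceil D^{0.3}\rceil$, and let $\W_j$ be the sum of the $\W_{P_i}$ in the $j$-th block. The number of blocks tends to infinity with $g$.

By Lemma \ref{lemma.X} and \eqref{eq.DS}, the unit roots of any $f\in\W$ are of three types.
\begin{enumerate}
\item[(I)] There are $(p-1)rD+e$ roots congruent to $1$, where $e=m_0+s-1$.
\item[(II)] For each $i$ and each $\zeta\in\mu_{(p-1)d_i}\setminus\mu_{p-1}$, exactly one root $\alpha_\zeta(f)$ is congruent to $\zeta$. We say that $\zeta$ \emph{belongs to} $R_i$.
\item[(III)] There are boundedly many other roots.
\end{enumerate}
We identify $\zeta$ with its Teichm\"uller lift. Hensel's lemma, applied to the characteristic polynomial of $\Psi$, gives $\alpha_\zeta\in\Z_p[\zeta][\W^\vee]$. Applied to $L(f,T)$, it gives $\alpha_\zeta(f)\in\Z_p[\zeta]$.

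\section{Solving $p$-adic Congruences}

In this section we show that $p$-adic functions on $W$ take prescribed values to high precision when their reductions modulo $p$ have large rank. A side condition of small degree can be imposed, at the cost of offering several alternative systems.

\begin{proposition}\label{prop.solve}
Let $2\leq\kappa\leq p$. Let $F_1,\dots,F_m:W\to\Z_p$ be functions whose $(\kappa+1+l(p-1))$-fold differences are divisible by $p^{l+1}$ for all $l\geq0$. Let $\T_i$ be the multilinear form given by the $\kappa$-fold differences of $F_i$ modulo $p$. Suppose that every nontrivial $\F_p$-linear combination of the $\T_i$ has rank at least $2^{\kappa+2}\kappa m^2p^K$.

Let $G:W\to\F_p$ be nonzero of degree at most $N$, let $J_0,\dots,J_N$ be disjoint subsets of $\{1,\dots,m\}$, and let $c_1,\dots,c_m\in\Z_p$. Then there are an index $a$ and a point $f\in W$ such that $G(f)\neq0$ and $F_i(f)\equiv c_i \bmod p^K$ for all $i\in J_a$.
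\end{proposition}

\begin{proof}
Replacing $F_i$ by $F_i-c_i-1$, we may assume that $c_i=-1$. Let $n=\dim W$. The graded ring attached to the degree filtration on functions $W\to\Fb$ is $\mathcal P=\Fb[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)$, and $\Delta_h$ induces the derivative $\partial_h$ on it. Let $\bar F_i\in\mathcal P_\kappa$ be the class of $F_i$. The forms $\partial_h\bar F_i$ have degree $\kappa-1<p$, so we may view them as polynomials. Their polarizations are $\T_i(h,\,\cdot\,)$.

\emph{Step 1: the Jacobian matrix.} Let $\T=\sum\lambda_i\T_i$ and $\bar F=\sum\lambda_i\bar F_i$, with $\lambda\in\Fb^m$ nonzero. The span of the Galois conjugates of $\lambda$ is spanned by at most $m$ of them, and it contains a nonzero $\F_p$-rational vector. Hence $\rk\T\geq2^{\kappa+2}\kappa mp^K$.

Let $x_0$ be a smooth point of a component of codimension $c$ of the reduced variety on which all $\partial_h\bar F$ vanish. Let $g_1,\dots,g_c$ generate its ideal in the completed local ring at $x_0$. Then $\partial_h\bar F(x_0+x)=\sum_lg_l(x)u_l(h,x)$, with $g_l(0)=0$ and $u_l$ linear in $h$. Taking the part of degree $\kappa-1$ in $x$ and polarizing gives $\rk\T\leq2^{\kappa-1}c$. Thus $c\geq8\kappa mp^K$. Now let $\lambda$ vary in $\PP^{m-1}$. The cone on which the matrix $\mathcal J=(\partial\bar F_i/\partial x_l)$ has rank less than $m$ has codimension at least $u:=4\kappa mp^K$.

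\emph{Step 2: relations have large degree.} Suppose that $(\Gamma_i)\in\mathcal P_d^m$ is nonzero and that $\sum_i\Gamma_i\,\partial_h\bar F_i=0$ for all $h$. We claim that $d\geq u-\kappa m$.

Let $\mathcal Q$ be the quotient of $\Fb[x]^m$ by the columns of $\mathcal J$. After a linear change of coordinates, which preserves the ideal $(x_1^p,\dots,x_n^p)$, the matrix $\mathcal J$ has rank $m$ at every nonzero point of the subspace $x_{u+1}=\dots=x_n=0$. The same holds for $u+m-1$ general linear combinations of its columns, because $\PP^{m-1}\times\PP^{u-1}$ has dimension $u+m-2$. Over $\Fb[x_1,\dots,x_u]$, the cokernel of these columns has finite length. It is therefore resolved by the Buchsbaum--Rim complex \cite[\S A2.6]{Eis}, whose last term is generated in degree $(\kappa-1)(u+m-1)$. So $\mathcal Q/(x_{u+1},\dots,x_n)\mathcal Q$ vanishes above degree
\[\sigma=(\kappa-1)(u+m-1)-u,\]
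and $\mathcal Q\otimes\mathcal P$ vanishes above degree $\sigma+(n-u)(p-1)$.

On the other hand, multiplication into $\mathcal P_{n(p-1)}$ is a perfect pairing. Thus $(\Gamma_i)$ defines a nonzero functional on $\mathcal Q\otimes\mathcal P$ in degree $n(p-1)-d$. It follows that $d\geq u(p-1)-\sigma\geq u-\kappa m$.

\emph{Step 3: products of binomial coefficients.} For $\mu\in\Z_{\geq0}^m$ put $B_\mu=\prod\binom{F_i}{\mu_i} \bmod p$. A nonzero value $\delta$ of an $l$-fold difference of $F_i$ satisfies $l\leq\kappa+(p-1)v(\delta)$. So Lemma \ref{lemma.binom} applies to $F_i$ with constant $\kappa$, and to $\Delta_hF_i$ with constant $\kappa-1$. In particular $B_\mu$ has a class $\Gamma_\mu\in\mathcal P_{\kappa|\mu|}$. By Vandermonde's identity,
\[\Delta_hB_\mu=\sum_{0\neq\mu'\leq\mu}B_{\mu-\mu'}\prod_i\binom{\Delta_hF_i}{\mu'_i},\]
and the term indexed by $\mu'$ has degree at most $\kappa|\mu|-|\mu'|$. Hence
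\[\partial_h\Gamma_\mu=\sum_{i:\,\mu_i>0}\Gamma_{\mu-e_i}\,\partial_h\bar F_i,\]
where the $e_i$ are the standard basis vectors. We have $\Gamma_0=1$. If $\Gamma_\mu=0$ with $|\mu|$ minimal, Step 2 gives $\kappa|\mu|>u-\kappa m$. Therefore $\Gamma_\mu\neq0$ whenever $|\mu|\leq mp^K$.

\emph{Step 4: the side condition.} The function $I_a=\prod_{i\in J_a}\binom{F_i}{p^K-1}$ is the indicator of the $a$-th system. By Step 3, the leading forms satisfy $\bar I_0\cdots\bar I_N\neq0$. Suppose that $GI_a=0$ for all $a$. Then the leading form $\bar G$ of $G$ is killed by every $\bar I_a$.

We claim that every $l$-fold derivative of $\bar G$ is killed by every product of $l+1$ of the $\bar I_a$. Indeed, if we differentiate such a relation and multiply by one more $\bar I_a$, the terms in which some $\bar I_a$ was differentiated vanish by induction. Some derivative of $\bar G$ of order at most $N$ is a nonzero constant. So $\bar I_0\cdots\bar I_N=0$, a contradiction.
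\end{proof}

\section{Ranks of the Variation Forms}

In this section we define the multilinear forms that govern the variation of the unit roots not congruent to $1$. We then show that they have small bias for most choices of $S_1$.

\subsection{Setup}\label{subsec.setup}

Let $\F$ be a finite field of characteristic $p$ and let $\zeta\in\F\setminus\{0,1\}$. Put $V_0=H^0(X,\Omega(S_0))\otimes\F$ and $V=H^0(X,\Omega(S))\otimes\F$. A \emph{boundary functional} is an $\F$-linear function $a$ of the residues along $S_0$ such that $a\Car=\zeta a$. Let $V^\flat\subseteq V_0$ be the common kernel of the boundary functionals. The action of $\Car$ on the residues along $S_0$ is semisimple, so $\zeta-\Car$ is invertible on $V^\flat$ modulo the holomorphic differentials. It is also invertible on $V/V_0$, where $\Car^D=1$.

Since $X\setminus\infty$ is affine, there is a family of differentials $\omega_x$, defined over $\F_p$ and depending regularly on $x\in X\setminus\infty$, with the following poles: a simple pole of residue $1$ at $x$, and simple poles of residue $-1/n_0$ at the points of $Q_1$. By averaging we arrange that $\theta^*\omega_{\theta x}=\omega_x$. If $x^{(p)}$ denotes the image of $x$ under Frobenius, then $\Car\omega_x-\omega_{x^{(p)}}$ is holomorphic and depends regularly on $x\in X\setminus\infty$.

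Independently of $S_1$, choose complements
\[V^\flat=\ker(\zeta-\Car\mid V^\flat)\oplus U_0',\qquad V_0=U\oplus U_0'=U''\oplus(\zeta-\Car)V^\flat .\]
Let $U'\subseteq V$ be the sum of $U_0'$ and the space of rational combinations of the $\omega_x$ with $x\in S_1$. Then $V=U\oplus U'$, and $\zeta-\Car:U'\to V/U''$ is bijective. We identify the dual of $U''$ with the functionals on $V$ that kill $(\zeta-\Car)U'$. The boundary functionals are among these, and they also kill $U'$. Every other such functional restricts to a nonzero $\zeta$-eigenfunctional on the holomorphic differentials.

\begin{defn}\label{def.datum}
A \emph{datum} over $(\F,\zeta)$ is a triple $\delta=(a,\varphi,b)$. Here $a$ is a functional on $U''$, $b\in U$ is nonzero, and $\varphi:V\to\F$ has the form $\varphi(\eta)=\sum_{\beta\in S_0}\Res_\beta(u_\beta\eta)$, where each local function $u_\beta$ has at most a simple pole. The datum is \emph{nondegenerate} if some $u_\beta$ has a pole, or if $\varphi=0$ and $a$ is not a boundary functional.

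For $k\geq2$ and $h_j\in\W_j$, put $E_h=\prod_{j\leq k}(1+\eps_jh_j)$. Let $\tilde b$ be the vector attached to $b$ by the Schur complement of $\zeta-\Car E_h$ on $V[\eps_1,\dots,\eps_k]$. The \emph{variation form} of $\delta$ is the multilinear map
\[\T_\delta(h_1,\dots,h_k)=\tp\bigl(a((\zeta-\Car E_h)\tilde b)+\varphi(\tilde b)\bigr)\in\F .\]
\end{defn}

If $\zeta$ is of type (II), we take $U=U''$ to be the $\zeta$-eigenline. Let $b_\zeta$ span it over $\F_p(\zeta)$, and let $a_\zeta$ be the boundary functional with $a_\zeta(b_\zeta)=1$. For $f\in\W$ we write $\T_{\zeta,f}$ for the variation form of $(0,\ \eta\mapsto a_\zeta\Car(f\eta),\ b_\zeta)$. If $\zeta$ belongs to $R_i$, then $a_\zeta$ only involves the residues along $R_i$, and this datum is nondegenerate when $f$ has a pole at $R_i$.

\subsection{The symbol of a datum}

Let $\K=\Fb(X)$, and write $Y\mapsto Y^{(p)}$ for the $p$-th power map on the second factor of $\F\otimes\K^{\mathrm{sep}}$. Given $\delta$, let $\Lambda_0$ be the functional on $V$ that equals $a$ on $U''$ and satisfies $\Lambda_0(\zeta-\Car)+\varphi=0$ on $U'$. Let $b_0\in V_0\setminus\{0\}$ be the constant term of $\tilde b$. Put
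\[g_\delta(x)=\varphi(\omega_x)-\Lambda_0(\Car\omega_x-\omega_{x^{(p)}}).\]
This is an element of $\F\otimes\F_p(X)$, regular outside $S_0\cup\infty$. Choose a solution of $Y^{(p)}-\zeta Y=g_\delta$ in $\F\otimes\K^{\mathrm{sep}}$. The \emph{symbol} of $\delta$ is the homomorphism
\[\sigma_\delta:\Gal(\K^{\mathrm{sep}}/\K)\to\F\otimes\Omega_\K,\qquad\tau\mapsto\zeta\,(\tau Y-Y)\,b_0 .\]
It is unramified outside $S_0\cup\infty$ and does not depend on $S_1$. For $\theta\in H$, define $\sigma_\delta^\theta$ in the same way from $\theta^*g_\delta$ and $\theta^*b_0$.

\begin{lemma}\label{lemma.symbol}
If $\delta$ is nondegenerate, then $\sigma_\delta\neq0$.
\end{lemma}

\begin{proof}
We must show that there is no solution $Y\in\F\otimes\K$. At a pole of such a $Y$, the function $Y^{(p)}-\zeta Y$ has a pole of order at least $p$. If $u_\beta$ has a pole, then $\varphi(\omega_x)$, and hence $g_\delta$, has a simple pole at $x=\beta$. So there is no solution in this case.

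Suppose now that $\varphi=0$ and that $a$ is nonzero on the holomorphic differentials. Choose a second family $\omega'_x$, with the same residues, that is regular for $x$ near $\infty$. Let $g'$ be the corresponding function. The difference $\omega_x-\omega_x'$ is holomorphic, and $u(x)=a(\omega_x-\omega_x')$ satisfies $g_\delta-g'=u^{(p)}-\zeta u$. If $Y$ is a solution, then $Y$ is regular outside $\infty$ and $Y-u$ is regular at $\infty$. So for every holomorphic $\eta$, the residues of $u\eta$ over $\infty$ sum to zero.

On the other hand, the residue theorem in the variable $x$ shows that the residues of $(\omega_x-\omega'_x)\,\eta(x)$ over $\infty$ sum to $\eta$. Thus the residues of $u\eta$ sum to $a(\eta)$, a contradiction.
\end{proof}

\subsection{Bounding the bias}

We write $\Tr$ for the trace from the coefficient field to $\F_p$, extended linearly.

\begin{proposition}\label{prop.bias}
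Fix $k\geq2$. Let $\delta_i$ be data over $(\F_i,\zeta_i)$ with $\sum_i[\F_i:\F_p]\leq D/(2^{k+1}p)$, and let $\lambda_i\in\F_i$. Suppose that
\begin{equation}\label{eq.hyp}
\sum_i\Tr\Bigl(\lambda_i\sum_{\theta\in H}\theta^k\sigma^\theta_{\delta_i}\Bigr)\neq0 .
\end{equation}
Then the expected bias of $\T=\sum_i\Tr(\lambda_i\T_{\delta_i})$, over the choice of $S_1$, is at most $p^{-D^{1.3}/3}$.
\end{proposition}

\begin{proof}
Fix all blocks but the first, and fix nonzero $h_j\in\W_j$ for $2\leq j\leq k$. Let $S'$ be $S$ with the first block removed. We will show that, for each $P$ in the first block, $\T(\,\cdot\,,h_2,\dots,h_k)$ can vanish on $\W_P$ only if the random point defining $P$ lies in a fixed set of probability at most $p^{-D/2}$. This suffices, because these points are independent and because $\dim\W_j\geq D^{1.3}/2$.

\emph{Step 1: linearizing in $h_1$.} Consider a single datum $\delta$. Let $E'=\prod_{j\geq2}(1+\eps_jh_j)$, let $\tp'$ be the coefficient of $\eps_2\cdots\eps_k$, and write $\tilde b=b'+\eps_1b''$. Let $\Lambda$ be the $\F[\eps_2,\dots,\eps_k]$-linear functional that equals $a$ on $U''$ and satisfies $\Lambda(\zeta-\Car E')+\varphi=0$ on $U'$. Since $(\zeta-\Car E_h)\tilde b$ has coefficients in $U''$, we may replace $a$ by $\Lambda$ in Definition \ref{def.datum}. Since $b''$ has coefficients in $U'$, this gives
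\begin{equation}\label{eq.linear}
\T_\delta(h_1,\dots,h_k)=-\tp'\Lambda\Car(h_1E'b').
\end{equation}
Both $b'$ and the restriction of $\Lambda$ to $H^0(X,\Omega(S'))$ are independent of the first block.

\emph{Step 2: a Frobenius equation.} For a geometric point $x$ of the first block, put $Y(x)=\Lambda(\omega_x)$. Then $Y(x^{(p)})=Y(x)^{(p)}$. The differential $\Car(E'\omega_x)-E'(x)\,\omega_{x^{(p)}}$ has poles only on $S'$. Applying the defining relation of $\Lambda$ to $\omega_x$, we get
\begin{equation}\label{eq.frob}
E'(x)\,Y(x)^{(p)}=\zeta Y(x)+g(x),\qquad g(x)=\varphi(\omega_x)-\Lambda\bigl(\Car(E'\omega_x)-E'(x)\,\omega_{x^{(p)}}\bigr).
\end{equation}
Here $g$ is a rational function of $x$, with constant term $g_\delta$.

Let $P$ be the $H$-orbit of the place of $x$, and let $\xi=t(x)$. The elements of $\W_P$ are the functions
\[h_1=yA(t)\sum_{l<D}\frac{c^{p^l}}{t-\xi^{p^l}},\]
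where $c\in\F_{p^D}$ is orthogonal to $1,\xi,\dots,\xi^{\deg A-2}$ under the trace form. Extend $\Lambda\Car$ linearly from $H^0(X,\Omega(2S'))$ to $H^0(X,\Omega(2S'+(\deg A)\infty))$, independently of the first block. The differential $yAE'b'/(t-\xi)$ differs from an element of this larger space by
\[\sum_{\theta\in H}(yAb'/dt)(\theta x)\,E'(\theta x)\,\omega_{\theta x}.\]
By \eqref{eq.frob}, $\Lambda\Car(E'(x)\omega_x)$ equals $\zeta Y(x)$ plus a rational function of $x$.

Let $\iota_\theta$ be the substitution $\eps_j\mapsto\theta^{-1}\eps_j$. Put $Y_\theta=\iota_\theta Y(\theta x)$ and $b_\theta=\iota_\theta\theta^*b'$. Since $\theta^*h_j=\theta h_j$, the $Y_\theta$ solve, at the point $x$, the equations
\begin{equation}\label{eq.system}
E'\,Y_\theta^{(p)}=\zeta Y_\theta+\iota_\theta\theta^*g .
\end{equation}
We substitute in \eqref{eq.linear}, use $\tp'=\theta^{k-1}\tp'\circ\,\iota_\theta$ and $\theta^*y=\theta y$, and sum over the data. This gives $\T(h_1,\dots,h_k)=\Tr_{\F_{p^D}/\F_p}(c\,\Theta(x))$, where
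\begin{equation}\label{eq.Theta}
\Theta=\varrho-\frac{yA}{dt}\sum_i\Tr\Bigl(\lambda_i\zeta_i\sum_{\theta\in H}\theta^k\,\tp'(Y_{i,\theta}\,b_{i,\theta})\Bigr)
\end{equation}
and $\varrho$ is a rational function. The coefficients of \eqref{eq.system} and \eqref{eq.Theta} do not depend on the first block. They have degree $D^{O(1)}$, because they arise by applying fixed linear functionals, in one variable, to rational sections on $X\times X$ whose polar divisors have degree $D^{O(1)}$.

\emph{Step 3: $\Theta$ is not rational.} Regard \eqref{eq.system}, for all $i$ and $\theta$, as a system of equations over $\K$. We claim that $\Theta\notin\K$ for every solution $\mathbf Y=(Y_{i,\theta})$ over $\K^{\mathrm{sep}}$.

Let $\mathcal L=\K(z_2,\dots,z_k)$, where $z_j^p-z_j=h_j$. The $h_j$ have disjoint nonempty sets of simple poles. So $\Gal(\mathcal L/\K)=\F_p^{k-1}$, and this group is generated by inertia over $S_1$. The element $Z=\prod(1+\eps_jz_j)$ satisfies $Z^{(p)}=E'Z$. Hence for $\tau\in\Gal(\K^{\mathrm{sep}}/\mathcal L)$, the vector $\mathbf c(\tau)=Z(\tau\mathbf Y-\mathbf Y)$ has constant coefficients and is additive in $\tau$. For $\tau'\in\Gal(\K^{\mathrm{sep}}/\K)$ we have
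\[\mathbf c(\tau'\tau\tau'^{-1})=(Z/\tau'Z)\,\mathbf c(\tau).\]
The elements $Z/\tau'Z$ span $\F_p[\eps_2,\dots,\eps_k]$. So the image of $\mathbf c$ is stable under multiplication by $\eps_2\cdots\eps_k$.

Given $\tau$, choose $\tau_1$ with $\mathbf c(\tau_1)=\eps_2\cdots\eps_k\,\mathbf c(\tau)$. Then $\tau_1\Theta-\Theta$ is $-yA/dt$ times the value of \eqref{eq.hyp} at $\tau$. If $\Theta\in\K$, the homomorphism \eqref{eq.hyp} therefore vanishes on $\Gal(\K^{\mathrm{sep}}/\mathcal L)$. It also vanishes on inertia over $S_1$, so it is zero. This proves the claim.

\emph{Step 4: counting.} The system \eqref{eq.system} has $(p-1)2^{k-1}\sum[\F_i:\F_p]\leq D/4$ scalar unknowns. Away from the poles of its coefficients, it defines a finite \'etale cover of $X$ of degree at most $p^{D/4}$. Comparing valuations in \eqref{eq.system} shows that the poles of all solutions are bounded by a divisor on $X$ of degree $D^{O(1)}$.

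If $\T(\,\cdot\,,h_2,\dots,h_k)$ vanishes on $\W_P$, then $\Theta(x)=u(\xi)$ for one of the boundedly many $u\in\F_p[t]$ of degree at most $\deg A-2$. By Step 3, the norm of $\Theta-u(t)$ from the cover is a nonzero function on $X$, of degree at most $p^{D/4}D^{O(1)}$. The point $x$ is either a zero of this norm or a pole of a coefficient. Since $\#X(\F_{p^D})\sim p^D$, this has probability at most $p^{-D/2}$.
\end{proof}

From now on, let $\kappa=p-2$ if $p\geq5$, and let $\kappa=3$ if $p=3$. Thus $2\le\kappa\le p$ and $\kappa\equiv-1 \bmod (p-1)$.

\begin{corollary}\label{cor.rank}
Fix finitely many pairs $(\F,\zeta)$ and finitely many integers $k_*\geq2$. With probability $1-o(1)$, the following hold.
\begin{enumerate}
\item For every nondegenerate datum $\delta$ over one of these pairs, and every $k_*$, there are $k\in[k_*,k_*+p-2]$ and $\lambda\in\F$ such that the $k$-linear form $\Tr(\lambda\T_\delta)$ has bias at most $p^{-D^{1.29}}$.
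\item Let $f\in\W_{S_0}$ have a pole at $R_i$. Let $\zeta$ run over representatives of the Frobenius orbits belonging to $R_i$, and let $\lambda_\zeta\in\F_p(\zeta)$ be not all zero. Then the $\kappa$-linear form $\sum_\zeta\Tr(\lambda_\zeta\T_{\zeta,f})$ has rank $\gg D^{1.29}$.
\end{enumerate}
\end{corollary}

\begin{proof}
There are $p^{O(D)}$ forms to consider. By Proposition \ref{prop.bias}, Markov's inequality and Theorem \ref{thm.CY}, it suffices to verify \eqref{eq.hyp}. The condition on degrees in (2) follows from Lemma \ref{lemma.partition}(1).

In (1), the sum of $\sum_\theta\theta^k\sigma_\delta^\theta$ over $p-1$ consecutive values of $k$ is $-\sigma_\delta$. This is nonzero by Lemma \ref{lemma.symbol}, so some $k$ and $\lambda$ work.

In (2), the spaces $U,U',U''$ are $H$-stable, and $\theta^*b_\zeta=\theta^lb_\zeta$ and $a_\zeta\theta^*=\theta^la_\zeta$ for some $l$. Since $\theta^*f=\theta f$, we get $\varphi\theta^*=\theta^{l-1}\varphi$, and likewise for $\Lambda_0$. Hence $\theta^*g_\delta=\theta^{1-l}g_\delta$ and $\sigma_\delta^\theta=\theta\sigma_\delta$. It follows that $\sum_\theta\theta^\kappa\sigma^\theta_\delta=-\sigma_\delta\neq0$. The conjugates of the various $b_\zeta$ have distinct eigenvalues, so they are linearly independent, and no cancellation can occur in \eqref{eq.hyp}.
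\end{proof}

\section{Irreducibility of the Weil Polynomial}

In this section we treat the three types of roots in turn and prove Theorem \ref{thm.main}. We fix a choice of $S_1$ satisfying Lemma \ref{lemma.redei} and the finitely many instances of Corollary \ref{cor.rank} used below.

\subsection{Roots congruent to 1}

Let $w\in S_1$. Its degree is divisible by $p$, and $1-\Car$ is invertible on $H^0(X,\Omega)$. So there is a unique differential $\eta_w$, fixed by $\Car$, whose only pole is a simple pole of residue $1$ at $w$. For $f\in\W$ define the \emph{R\'edei matrix}
\[M(f)=\bigl(\Tr\Res_w(f\eta_{w'})\bigr)_{w,w'\in S_1},\]
where the trace is from the residue field of $w$ to $\F_p$. It is linear in $f$, and $M_{\theta w,\theta w'}=\theta M_{w,w'}$. For $f\in\W_{S_0}$ it is diagonal, with entries $\Tr_wf$.

\begin{lemma}\label{lemma.redei}
With probability $1-o(1)$, the following hold.
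\begin{enumerate}
\item The map $f\mapsto(\Tr_{w_i}f)_i$ sends $\W_{R_s}$ onto $\F_p^r$.
\item There is $f_*\in\W_{R_s}\oplus\bigoplus\W_{P_i}$ such that $\det(1-TM(f_*))=\Phi(T^{p-1})$, where $\Phi\in\F_p[T]$ is irreducible of degree $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the functions $u\in H^0(X,\cO_X(w_i))$ with $\Tr_{\theta w_i}u=0$ for all $\theta\neq1$, and let $N_i$ be a complement of the constants in this space. Then $\dim N_i\gg D$. For nonzero $u\in N_i$ and nonzero $(\lambda_\theta)\in\F_p^H$, the function $\sum\lambda_\theta\theta^*u$ is nonconstant and has $O(D)$ poles, all simple. By Weil's bound for character sums and Fourier inversion on $N_i$, for $i'\neq i$ the functional $\sum\lambda_\theta\Tr_{\theta w_{i'}}$ on $N_i$ takes any given value with probability at most $p^{-cD}$, for some $c>0$. There are only $p^{O(r)}$ possible linear relations. So with probability $1-o(1)$, for every $i$ the functionals $\Tr_{w'}$ with $w'\in S_1\setminus P_i$ are independent on $N_i$. The same argument proves (1), since $d_s\gg D$.

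For $u_i\in N_i$, let $f=\sum_i\sum_\theta\theta^{-1}\theta^*u_i$. The residue theorem gives $M(f)_{w_i,w'}=-\Tr_{w'}u_i$ for $w'\neq w_i$. Adding an element of $\W_{R_s}$ adjusts the diagonal. Thus the rows indexed by the $w_i$ can be prescribed freely, subject to $M_{w_i,\theta w_i}=0$ for $\theta\neq1$.

The matrix $M$ permutes the $p-1$ eigenspaces of $H$ cyclically, through the $r\times r$ matrices
\[M^{(l)}=\Bigl(\sum_\theta\theta^lM_{w_i,\theta w_{i'}}\Bigr)_{i,i'} .\]
These can be any matrices with a common diagonal. Choose an irreducible polynomial of degree $r$ and trace zero. Take $M^{(0)}$ to be the identity plus its companion matrix, and take every other $M^{(l)}$ to be the identity. Then $\det(1-TM)=\det(1-T^{p-1}M^{(0)})$.
\end{proof}

Let $\W_*=\{f\in\W:M(f)=M(f_*)\}$. By Riemann--Roch and Lemma \ref{lemma.redei}(1), we have:
\begin{equation}\label{eq.move}
\parbox{0.85\textwidth}{for each $w\in S_0\setminus\{R_s\}$, some subspace of $\W_{\{w,R_s\}}\cap\ker M$ maps isomorphically onto the space of polar parts at $w$ on which $H$ acts by $\theta$.}
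\end{equation}
This space has dimension $n_0$ for $w=Q_i$, and dimension $d_i$ for $w=R_i$.

\begin{proposition}\label{prop.mainorbit}
Every $f\in\W_*$ has a pole at each place of $S_1$. Its roots of type (I) consist of one Galois orbit over $\Q_p$ of size $(p-1)rD$, together with $e$ other roots. For $\alpha$ in this orbit, $(\alpha-1)^{(p-1)D}/p$ is a unit whose reduction has degree $r$ over $\F_p$.
\end{proposition}

We call this orbit the \emph{main orbit}, and we call the other $e$ roots the \emph{extra roots}.

\begin{proof}
If $f$ were regular at some $w\in S_1$, the corresponding row of $M(f)$ would vanish off the diagonal. Then $M(f)$ would have an eigenvalue in $\F_p$, which it does not.

The generalized $1$-eigenspace of $\Car$ on $V^+$ injects into the space of residues along $S$. On it we have $(\Car-1)^D=0$, and $(\Car-1)^{D-1}$ is the operator $\Pi:\eta\mapsto\sum_{w\in S_1}(\Tr\Res_w\eta)\,\eta_w$. The operator $\Pi$ kills the other generalized eigenspaces. So over $\F_p[[T]]$ we have $T^D(1+T-\Car)^{-1}=\Pi+O(T)$.

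Now let $T\in\overline{\Q}_p$ satisfy $v(T^D)=v(\pi)$. Since $v(\pi)<1$, we get $T^D(1+T-\Psi(0))^{-1}\equiv\Pi \bmod\m$. By \eqref{eq.E} we have $\Psi(f)\equiv\Psi(0)+\pi\Car f \bmod\pi^2$. Therefore
\[\frac{\det(1+T-\Psi(f))}{\det(1+T-\Psi(0))}\equiv\det\bigl(1-\pi T^{-D}M(f)\bigr)\equiv\Phi\bigl(-p/T^{(p-1)D}\bigr)\mod\m .\]
The denominator has no zero on this circle. So the numerator has a zero $T=\alpha-1$ on it such that $-p/T^{(p-1)D}$ reduces to a root of $\Phi$. The ramification index of $\Q_p(\alpha)$ is then divisible by $(p-1)D$, and its residue degree is divisible by $r$. There are only $(p-1)rD+e$ roots of type (I), so $\alpha$ has degree exactly $(p-1)rD$.
\end{proof}

\begin{proposition}\label{prop.extra}
There is a function $G_0:\W_*\to\F_p$, of degree bounded independently of $n_0$, such that the extra roots of $f$ are congruent to $1$ modulo $p^2$ whenever $G_0(f)\neq0$. Fix $n_0$ larger than this degree bound. Then a proportion $\gg1$ of the $f\in\W_*$ satisfy $G_0(f)\neq0$ and have a pole at every $Q_i$.
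\end{proposition}

\begin{proof}
The kernel of $1-\Car$ on $V^+$ has dimension $(p-1)r+e$. Choose a basis of the kernel containing the $\eta_w$, and coordinates on the cokernel containing the $\Tr\Res_w$, for $w\in S_1$. Let $\Xi$ be the corresponding Schur complement of $1+pT-\Psi$ over $\cO[\W^\vee][[T]]$. All entries of $\Xi(f)$ are divisible by $\pi$, and the $S_1\times S_1$ block of $\Xi(f)/\pi$ is congruent to $-M(f)$ modulo $\pi$.

The $l$-fold differences of the entries of $\Xi/\pi$ are divisible by $\pi^{l-1}$. On $\W_*$, the entries of the $S_1\times S_1$ block are constant modulo $\pi$, so their $l$-fold differences have valuation at least $lv(\pi)/2$. Each term of the determinant involves at most $2e$ other entries. By the product rule, the $l$-fold differences of $\det(\Xi/\pi)$ on $\W_*$ have valuation at least $(l/2-e)v(\pi)$.

Let $G_0$ be the indicator function of the condition $\det(\Xi/\pi)\equiv0 \bmod(p^{2e},T^e)$. By Corollary \ref{cor.indicator}, its degree is bounded in terms of $p$ and $e$ alone.

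The main orbit contributes $p^r$ times a unit of $\cO[[T]]$ to $\det(1+pT-\Psi(f))$. So $\pi^e\det(\Xi(f)/\pi)$ is a unit multiple of $\prod(1+pT-\alpha)$, where $\alpha$ runs over the extra roots. Write $\prod(1+T-\alpha)=\sum q_lT^l$. If $G_0(f)\neq0$, then $v(q_l)\geq2e-l\geq2(e-l)$ for $l<e$, and hence $v(\alpha-1)\geq2$ for every extra root.

The function $f_*$ is regular at the $e$ places $w\in S_0\setminus\{R_s\}$. These are $H$-stable, so $\Tr_wf_*=0$, and each contributes a factor $1-T^{\deg w}$ to $L(f_*,T)$. Thus the extra roots of $f_*$ all equal $1$, and $G_0(f_*)\neq0$.

Starting from $f_*$, move along the subspaces in \eqref{eq.move} for $Q_1,\dots,Q_{m_0}$ in turn. Since $n_0>\deg G_0$, \eqref{eq.RM} lets us make a nonzero move each time while keeping $G_0\neq0$. We reach a point with a pole at every $Q_i$. For each $i$, choose a linear form in the polar part at $Q_i$ that is nonzero at this point. Applying \eqref{eq.RM} to the product of $G_0$ and these forms proves the last assertion.
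\end{proof}

\subsection{Variation of the other roots}

Let $W$ be the space of $h\in\bigoplus\W_{P_i}$ such that $M(h)=0$ and $h$ vanishes to order at least $2$ along $S_0$. Put $W_j=W\cap\W_j$. Since $r^2=O(D)$, the codimension of $W_j$ in $\W_j$ is $O(D)$. We now apply Proposition \ref{prop.Psi} with a basis of $\W$ that contains bases of $W$ and of every $W_j$. For $f\in\W$, restriction to $f+W$ turns $\Psi$ into a matrix over $\cO[W^\vee]$.

Let $\alpha\in\cO'$ be a unit with reduction $\zeta\neq1$, and let $\F$ be the residue field of $\cO'$. Enlarge the space $U'$ of \S\ref{subsec.setup} by a complement of $V$ in $V^+\otimes\F$ that is killed by the boundary functionals. Lift $U,U',U''$ and the space of boundary functionals to the Witt vectors of $\F$, and extend scalars to $\cO'$. Let $\Xi_\alpha$ be the Schur complement of $\alpha-\Psi$ on $f+W$. Bars will denote reduction modulo $\m$.

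\begin{lemma}\label{lemma.variation}
Let $h=(h_1,\dots,h_k)\in\prod W_j$ with $k\geq2$. Let $a$ be a functional on the lift of $U''$, and let $b$ be a primitive vector in the lift of $U$.
\begin{enumerate}
\item We have $(a\Xi_\alpha b)[h]=\T_{(\bar a,0,\bar b)}(h)$.
\item If $a$ lies in the lifted space of boundary functionals, then $a\Xi_\alpha b$ is a constant plus $\pi\mu$, where $\mu\in\cO'[W^\vee]$. Moreover $\mu[h]=-\T_{(0,\varphi,\bar b)}(h)$, where $\varphi(\eta)=\bar a\Car(f\eta)$.
\item If $\zeta$ belongs to $R_i$, then $\alpha_\zeta=\zeta+\pi\mu$ on $f+W$, where $\mu\in\cO[\zeta][W^\vee]$ and $\mu[h]=\T_{\zeta,f}(h)$. This value depends only on $h$ and on the polar part of $f$ at $R_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use one observation repeatedly. Suppose that a free submodule containing $V$ is stable under $\Car E$, with free quotient. Then $\alpha-\Car E$ is invertible on the quotient, so the submodule contains $\tilde b$. After the substitution \eqref{eq.E}, this applies to $V$ itself, because $\Car$ turns poles of order at most $3\leq p$ into simple poles. Part (1) follows.

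Over $(\cO'/\pi)[W^\vee]$, only basis vectors of $W$ occur in $E$, so $E-1$ vanishes along $S_0$. Hence $\tilde b$ has at most simple poles along $S_0$. For $a$ as in (2) we get $a\Xi_\alpha b=(\alpha-\zeta)a(\tilde b)=(\alpha-\zeta)a(b)$, which is constant. After the substitution \eqref{eq.E}, the same computation modulo $\pi^2$ gives
\[a\Xi_\alpha b=(\alpha-\zeta)a(b)-\pi\,a\Car(f\tilde b),\]
since $f(E_h-1)\tilde b$ is regular along $S_0$. Applying $\tp$ proves (2).

For (3), apply these two computations to the eigenvector for $\alpha_\zeta$ on which $a_\zeta$ takes the value $1$. The first gives $\alpha_\zeta\equiv\zeta \bmod\pi$. After \eqref{eq.E}, the eigenvector is therefore congruent to $\tilde b_\zeta$ modulo $\pi$, and the second gives $\alpha_\zeta=\zeta+\pi a_\zeta\Car(f\tilde b_\zeta)$. The residues of $\tilde b_\zeta$ along $R_i$ form the normalized $\zeta$-eigenvector of $\Car$, so they do not involve the $\eps_j$. If $f$ is regular at $R_i$, it follows that $\tp a_\zeta\Car(f\tilde b_\zeta)=0$.
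\end{proof}

\subsection{Factors of bounded degree}

Let $b_1\geq1$ be a bounded integer that is at least the number of extra roots plus the number of roots of type (III). Let $\mathcal A$ be the set of Weil $p$-numbers in $\overline{\Q}_p$ of degree at most $2b_1$ over $\Q$ that are units not congruent to $1$. It is finite and depends only on $p$.

\begin{proposition}\label{prop.bounded}
There is a bounded integer $N$ with the following property. Let $f_0\in\W_*$ have a pole at every place of $S_0$ and satisfy $G_0(f_0)\neq0$. Then there is a nonzero function $G:f_0+W\to\F_p$ of degree at most $N$ such that, whenever $G(f)\neq0$, we have $G_0(f)\neq0$ and no element of $\mathcal A$ is a unit root of $f$.
\end{proposition}

\begin{proof}
We start with $G=G_0$ and shrink its support a bounded number of times. Fix $\alpha\in\mathcal A$, and let $\cO'$ be the ring of integers of $\Q_p(\alpha,\pi)$. The matrix $\Xi=\Xi_\alpha$ has size at most $b_1$. Order its elementary divisors by increasing valuation. Suppose that the first $l$ of them have valuation at most $c$ on the support of $G$, where $c$ and $\deg G$ are bounded. We will arrange the same for $l+1$, with larger bounds. When $l$ reaches the size of $\Xi$, we have $\det(\alpha-\Psi(f))\neq0$ on the support, and we pass to the next $\alpha$.

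It is enough to find one point of the support at which the first $l+1$ elementary divisors have bounded valuation. We can then multiply $G$ by the indicator function of a level set of $\Xi$ modulo a bounded power of $p$, which has bounded degree by Corollary \ref{cor.indicator}.

Choose $f_1$ with $G(f_1)\neq0$, and choose bases that put $\Xi(f_1)$ in Smith normal form. Let $a\Xi b$ be the $(l+1,l+1)$ entry. Write $a=a_1+a_2$, with $a_2$ in the lifted space of boundary functionals and $a_1$ in a fixed complement. Let $\varpi$ generate the ideal spanned by the coordinates of $a_1$ and $\pi a_2$, so that $v(\varpi)\leq v(\pi)$. By Lemma \ref{lemma.variation}, $a\Xi b$ is a constant plus $\varpi\mu$, where $\mu[h]=\T_\delta(h)$ and
\[\delta=\Bigl(\overline{a_1/\varpi},\ \ \eta\mapsto-\overline{\pi a_2/\varpi}\;\Car(f_1\eta),\ \ \bar b\Bigr).\]
This datum is nondegenerate, because $f_1$ has a pole at every place of $S_0$. By Corollary \ref{cor.rank}(1), we can choose a bounded $k\geq2$, with $k>\deg G$ and $(k-1)v(\pi)>c$, such that some $\Tr(\lambda\T_\delta)$ has bias at most $p^{-D^{1.29}}$.

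If $v(a\Xi(f_1)b)\leq k$, then $f_1$ is the required point. Otherwise, let $\mathcal Z$ be the set of $h\in\prod_{j\leq k}W_j$ with the following property: for every proper subset $J$ of $\{1,\dots,k\}$, both $G$ and $\Xi \bmod p^k$ take the same value at $f_1+\sum_{j\in J}h_j$ as at $f_1$. This set contains $0$, and its indicator function has bounded degree. By \eqref{eq.RM}, its density in $\prod\W_j$ is at least $p^{-O(D)}$. So by \eqref{eq.box} there is $h\in\mathcal Z$ with $\T_\delta(h)\neq0$.

Put $f_2=f_1+\sum h_j$. Since $k>\deg G$, we have $G(f_2)=G(f_1)\ne0$. We also have
\[\Xi(f_2)\equiv\Xi(f_1)+\Delta_{h_1}\cdots\Delta_{h_k}\Xi(f_1)\mod p^k .\]
The last matrix is divisible by $\pi^k$. By \eqref{eq.diff}, its $(l+1,l+1)$ entry has valuation $v(\varpi\pi^k)\leq(k+1)v(\pi)<k$, so the same entry of $\Xi(f_2)$ has this valuation. Eliminating the first $l$ rows and columns changes this entry by an element of valuation at least $2kv(\pi)-c>(k+1)v(\pi)$. Hence the leading minor of $\Xi(f_2)$ of size $l+1$ has valuation at most $lc+k$, and $f_2$ is the required point.
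\end{proof}

\subsection{The remaining factors}\label{subsec.final}

Choose disjoint sets $I_0,\dots,I_N$, each consisting of $100(b_1+1)$ positive integers prime to $p$, and let $I$ be their union. These depend only on $p$. We now fix $z_0>\max(n_0,p^{\max I})$. Every $\zeta$ of type (II) has order divisible by a prime exceeding $z_0$, so its degree over $\F_p$ exceeds $\max I$.

Let $\zeta$ run over representatives of the Frobenius orbits of type (II), and let $n\in I$. Define
\[F_{\zeta,n}(f)=\Tr_{\Q_p(\zeta)/\Q_p}\bigl(\alpha_\zeta(f)^n+(p/\alpha_\zeta(f))^n\bigr)\in\Z_p .\]
By Lemma \ref{lemma.partition}, there are $O(D^{0.1})$ of these functions.

\begin{lemma}\label{lemma.generic}
All but a proportion $o(1)$ of the $f\in\W_*$ have the following two properties. The function $f$ has a pole at every $R_i$. Every nontrivial $\F_p$-linear combination of the forms $\Tr(n\zeta^{n-1}\T_{\zeta,f})$ on $W_1\times\dots\times W_\kappa$ has rank at least $D^{1.28}$.
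\end{lemma}

\begin{proof}
Let $[f]_i$ be the polar part of $f$ at $R_i$, and choose $f\in\W_*$ uniformly. Given $[f]_1,\dots,[f]_{i-1}$, each value of $[f]_i$ has probability at most $p^{-d_i/2}$. For $i<s$ this follows from \eqref{eq.move}. For $i=s$ it holds because $\W_{R_s}\cap\ker M$ has dimension at least $d_s-\deg A-r$. This gives the first property.

Fix a nontrivial combination, and let $i$ be the largest index such that it involves some $\zeta$ belonging to $R_i$. Write it as $\sum\Tr(\lambda_\zeta\T_{\zeta,f})$. The elements $n\zeta^{n-1}$ with $n\in I$ are linearly independent over $\F_p$, so $\lambda_\zeta\neq0$ for some $\zeta$ belonging to $R_i$. By Lemma \ref{lemma.variation}(3), the combination depends only on $[f]_1,\dots,[f]_i$.

Fix $[f]_1,\dots,[f]_{i-1}$. The forms obtained from two different values of $[f]_i$ differ by the restriction to $\prod W_j$ of a form in Corollary \ref{cor.rank}(2). This difference has rank $\gg D^{1.29}$, since the restriction costs only $O(D)$. So at most one value of $[f]_i$ gives rank less than $D^{1.28}$.

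A squarefree polynomial of degree $d$ over $\F_p$ has $O(d/\log d)$ irreducible factors. So there are $p^{O(d_i/\log d_i)}$ combinations with a given $i$, and the union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Proposition \ref{prop.extra} and Lemma \ref{lemma.generic}, there is $f_0\in\W_*$ that has a pole at every place of $S_0$, satisfies $G_0(f_0)\neq0$, and has the rank property of that lemma. Every $f\in f_0+W$ has the same polar parts along $S_0$. By Proposition \ref{prop.mainorbit} and Lemma \ref{lemma.curve}, every such $C_f$ is an ordinary curve of genus $g$. Let $G$ be given by Proposition \ref{prop.bounded}, and choose $f_1$ with $G(f_1)\neq0$. Choose $K$ with $p^K\asymp D^{1.05}$.

\emph{Choosing the targets.} Let $c_*$ be a constant, large in terms of $p$ and $I$. For a monic polynomial $B$, let $s_n(B)$ be the sum of the $n$-th powers of its roots. We claim that there are $c_n\in\Z/p^K\Z$, for $n\in I$, with the following property.
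\begin{equation}\label{eq.targets}
\parbox{0.85\textwidth}{For each $a\in\{0,\dots,N\}$, each integer $1\leq u\leq D^{0.1}$, and each monic $B\in\Z_p[T]$ of degree at most $2b_1$, there is $n\in I_a$ such that $up^2c_n+s_n(B)$ is not congruent modulo $p^K$ to an integer in $[-c_*D,c_*D]$.}
\end{equation}
Indeed, choose the $c_n$ independently and uniformly. Then $up^2c_n$ is uniformly distributed on the multiples of a power of $p$ that is at most $D$. So for fixed $u,B,n$, the congruence holds with probability $O(D/p^K)=O(D^{-0.05})$. There are $O(p^{2b_1K})$ choices of $B$ modulo $p^K$. Hence \eqref{eq.targets} fails with probability $O(D^{0.1+2.1b_1-5(b_1+1)})=o(1)$.

\emph{Reaching the targets.} By Lemma \ref{lemma.variation}(3), on $f_1+W$ each $F_{\zeta,n}$ is a constant plus $\pi\mu$, where $\mu$ is a group ring element with $\mu[h]=\Tr(n\zeta^{n-1}\T_{\zeta,f_0}(h))$ on $\prod_{j\le\kappa}W_j$. In particular its $l$-fold differences lie in $\Z_p$ and are divisible by $\pi^{l+1}$, for $l\geq1$.

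If $p\geq5$, put $F'_{\zeta,n}=(F_{\zeta,n}-F_{\zeta,n}(f_1))/p$. If $p=3$, this function is linear modulo $3$ in $f-f_1$. In that case we restrict to the subspace of codimension $O(D^{0.1})$ on which all these linear forms vanish, and we put $F'_{\zeta,n}=(F_{\zeta,n}-F_{\zeta,n}(f_1))/9$.

In both cases the $F'_{\zeta,n}$ take values in $\Z_p$, and we have divided by a unit multiple of $\pi^{\kappa+1}$. So they satisfy the divisibility hypothesis of Proposition \ref{prop.solve}. By \eqref{eq.diff} and the choice of $f_0$, every nontrivial combination of their $\kappa$-linear forms has rank at least $D^{1.28}-O(D^{0.1})$. The proposition requires only $O(D^{0.2}p^K)=O(D^{1.25})$. We apply it with $J_a=\{(\zeta,n):n\in I_a\}$.

Let $e_{\zeta,n}\in[0,p^2)$ be the residue of $F_{\zeta,n}(f_1)$ modulo $p^2$. We obtain an index $a$ and a function $f\in f_0+W$ with $G(f)\neq0$ and
\begin{equation}\label{eq.reach}
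F_{\zeta,n}(f)\equiv e_{\zeta,n}+p^2c_n \mod p^K\qquad\text{for all }\zeta\text{ and all }n\in I_a .
\end{equation}

\emph{Irreducibility.} Let $\chi$ be the characteristic polynomial of Frobenius of $C_f$, and suppose that it is reducible over $\Q$. The main orbit occurs only once, so $\chi$ has a monic irreducible factor $\chi_1\in\Z[T]$ with no root in it. The roots of $\chi_1$ come in pairs $\alpha,p/\alpha$ with $\alpha$ a unit. Its unit roots consist of $u\leq D^{0.1}$ full orbits of type (II) and at most $b_1$ other roots. Let $B\in\Z_p[T]$ be the factor of $\chi_1$ formed by these other roots and their partners.

Suppose that $u\geq1$. Since $\deg\chi_1=O(D)$, the Weil bound shows that $s_n(\chi_1)$ is an integer of size $O(D)$ for $n\in I$. By \eqref{eq.reach}, for every $n\in I_a$ it is congruent modulo $p^K$ to $up^2c_n+s_n(B)$ plus an integer in $[0,up^2)$. This contradicts \eqref{eq.targets}.

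So $u=0$ and $\deg\chi_1\leq2b_1$. Since $G(f)\neq0$, no root of $\chi_1$ lies in $\mathcal A$. All its unit roots are therefore extra roots, and they are congruent to $1$ modulo $p^2$. Thus the nonzero integer $\chi_1(1)$ is divisible by $p^{\deg\chi_1}$. But $|\chi_1(1)|\leq(1+\sqrt p)^{\deg\chi_1}<p^{\deg\chi_1}$. This contradiction shows that $\chi$ is irreducible.

\emph{Absolute simplicity.} Suppose that the ratio of two distinct roots of $\chi$ is a root of unity, of order $d>1$. Since $\chi$ is irreducible, for every root $\alpha$ there is a root $\alpha'$ such that $\alpha'/\alpha$ has order $d$. Taking $\alpha$ of type (II), we see that $d$ is not a power of $p$, since no other root has the same reduction as $\alpha$.

Now take $\alpha$ in the main orbit. Write $\alpha'=\xi_0\xi_1^{-1}\alpha$, where $\xi_0\neq1$ has order prime to $p$ and $\xi_1$ has $p$-power order. At most $b_1$ roots reduce to $\xi_0$, and they are the roots of a polynomial over an unramified extension of $\Q_p$. So $v(\alpha-\xi_1)=v(\alpha'-\xi_0)\geq1/b_1$, which exceeds $v(\alpha-1)=1/((p-1)D)$. It follows that $\xi_1$ has order $pD$, and that
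\[(\alpha-1)^{(p-1)D}/p\equiv(\xi_1-1)^{(p-1)D}/p\equiv-1\mod\m .\]
This contradicts Proposition \ref{prop.mainorbit}, since $r>1$.

Hence $\Q(\alpha^d)=\Q(\alpha)$ for every root $\alpha$ and every $d\geq1$. The characteristic polynomial of Frobenius therefore stays irreducible over every finite extension of $\F_p$, and the Jacobian of $C_f$ is absolutely simple.
\end{proof}

\subsection{Further generalizations}\label{subsec.further}

The construction needs $g$ to be much larger than $p$, and we have not estimated $g_0(p)$. The sieve results \cite{Chav,Kow} need the field to be much larger than $g$. A complete answer to the question of Howe and Zhu would have to cover the range in between. Our assumption that $p$ is odd enters through the inclusion $p\in\pi^2\cO$, which allows the Cartier operator to compute $\Psi$ modulo $\pi^2$.

\begin{thebibliography}{99}

\bibitem{AB} Y. Aubry and R. Blache, \emph{On some questions related to the Gauss conjecture for function fields}, J. Number Theory \textbf{128} (2008), 2053--2062.

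\bibitem{BNS} L. Babai, N. Nisan and M. Szegedy, \emph{Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs}, J. Comput. System Sci. \textbf{45} (1992).

\bibitem{BS} B. Bhatt and A. K. Singh, \emph{The $F$-pure threshold of a Calabi--Yau hypersurface}, Math. Ann. \textbf{362} (2015).

\bibitem{CO} C.-L. Chai and F. Oort, \emph{A note on the existence of absolutely simple Jacobians}, J. Pure Appl. Algebra \textbf{155} (2001).

\bibitem{Chav} N. Chavdarov, \emph{The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy}, Duke Math. J. \textbf{87} (1997).

\bibitem{CY} Q. Chen and K. Ye, \emph{Stability of ranks under field extensions}, Discrete Anal. (2025), no.~27; arXiv:2409.04034.

\bibitem{CM} A. Cohen and G. Moshkovitz, \emph{Partition and analytic rank are equivalent over large fields}, Duke Math. J. \textbf{172} (2023).

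\bibitem{Crew} R. Crew, \emph{$L$-functions of $p$-adic characters and geometric Iwasawa theory}, Invent. Math. \textbf{88} (1987).

\bibitem{SGA} P. Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.

\bibitem{Eis} D. Eisenbud, \emph{Commutative Algebra with a View Toward Algebraic Geometry}, Grad. Texts in Math. 150, Springer, 1995.

\bibitem{EHR} N. D. Elkies, E. W. Howe and C. Ritzenthaler, \emph{Genus bounds for curves with fixed Frobenius eigenvalues}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem{EK} M. Emerton and M. Kisin, \emph{Unit $L$-functions and a conjecture of Katz}, Ann. of Math. \textbf{153} (2001).

\bibitem{HZ} E. W. Howe and H. J. Zhu, \emph{On the existence of absolutely simple abelian varieties of a given dimension over an arbitrary field}, J. Number Theory \textbf{92} (2002); arXiv:math/0002205.

\bibitem{Ingham} A. E. Ingham, \emph{On the difference between consecutive primes}, Quart. J. Math. \textbf{8} (1937).

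\bibitem{KS} N. M. Katz and P. Sarnak, \emph{Random Matrices, Frobenius Eigenvalues, and Monodromy}, Amer. Math. Soc., 1999.

\bibitem{KLP} D. Kazhdan, A. Lampert and A. Polishchuk, \emph{Schmidt rank and singularities}, Ukrainian Math. J. \textbf{75} (2024).

\bibitem{KMZ} S. Kopparty, G. Moshkovitz and J. Zuiddam, \emph{Geometric rank of tensors and subrank of matrix multiplication}, Discrete Anal. (2023); arXiv:2002.09472.

\bibitem{Kow} E. Kowalski, \emph{The large sieve, monodromy and zeta functions of curves}, J. Reine Angew. Math. \textbf{601} (2006).

\bibitem{KPS} P. Koymans, C. Pagano and M. Shusterman, \emph{Chowla's non-vanishing conjecture over $\F_q(T)$}, arXiv:2609.11855.

\bibitem{Mori} S. Mori, \emph{The endomorphism rings of some abelian varieties}, Japan. J. Math. \textbf{2} (1976).

\bibitem{Smith} A. Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

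\bibitem{Wilson} R. M. Wilson, \emph{A lemma on polynomials modulo $p^m$ and applications to coding theory}, Discrete Math. \textbf{306} (2006).

\bibitem{Zarhin} Yu. G. Zarhin, \emph{Hyperelliptic Jacobians without complex multiplication}, Math. Res. Lett. \textbf{7} (2000).

\end{thebibliography}

\end{document}
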